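\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{informal}{Theorem (informal)}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),itemsep=2pt}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Exp}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\bu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm d}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}

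\title{Deterministic billiards with rough walls\\ in generalized parabolic domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the billiard in an unbounded convex planar domain $\{|y|\le g(x)\}$ whose boundary has been replaced by a chain of small circular bumps. Reflections are specular, the scale of the bumps is fixed, and their arrangement need not be periodic or random. For widths of polynomial, sub-linear growth, we prove that the billiard is recurrent and ergodic if $\int^\infty \ud x/(g(x)^2\log x)$ diverges, and that otherwise almost every trajectory escapes to infinity. For $g(x)=x^\gamma$, recurrence holds exactly when $\gamma\le 1/2$. Thus the threshold conjectured for stochastic billiards with Knudsen's cosine law holds for a mechanical system of the kind that they are meant to model. The proof compares the Liouville flux through the table with the capacity of an electrical network.
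\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

Stochastic billiards describe a particle that bounces elastically off a wall which is rough on a small scale. In this paper we keep the rough wall and remove the randomness. For a concave function $g$, let
\[
\cD_g:=\{(x,y)\in\R_+\times\R: |y|\le g(x)\}.
\]
The choice $g(x)=x^\gamma$, $0<\gamma<1$, gives the \emph{generalized parabolic} domains of \cite{dcmw}. We line $\partial\cD_g$ with small overlapping discs, each touching $\cD_g$ from the outside. A point particle moves at unit speed and reflects specularly from the discs: see Figure~\ref{fig}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=1.1]
\foreach \x in {0,3,6} \draw[thick] (\x,0) arc (90:41.4:2);
\foreach \x in {3,6,9} \draw[thick] (\x,0) arc (90:138.6:2);
\draw[dashed] (0,0)--(9,0);
\foreach \x in {0,3,6,9} \fill (\x,0) circle (1.5pt);
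\draw[->,>=stealth] (3.187,1.370)--(5.316,-0.121)--(5.730,1.425);
\node[below] at (3,-0.05) {$z_j$};
\node[below] at (6,-0.05) {$z_{j+1}$};
\node[above] at (3.9,0) {$e_j$};
\end{tikzpicture}
\caption{A short piece of the wall, and a trajectory that visits the pocket between two consecutive discs.}
\label{fig}
\end{figure}

Let $X_t$ be the horizontal coordinate of the particle at time $t$. We call the billiard \emph{recurrent} if $\liminf_{t\to\infty}X_t<\infty$ for Lebesgue-almost every initial position and direction, and \emph{transient} if $X_t\to\infty$ for almost every one. With a smooth wall the billiard is transient for every $\gamma$, because each reflection increases the horizontal velocity. With random reflections, da Costa, Menshikov and Wade \cite{dcmw} found a phase transition in $\gamma$. Their assumptions exclude the physically natural cosine law, for which they conjectured the critical value $1/2$. Our main result, Theorem~\ref{thm:main}, contains the following statement.

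\begin{informal}
Let $g(x)=x^\gamma$, and let the discs have any sufficiently small, comparable sizes. Then the deterministic billiard is recurrent and ergodic if $\gamma\le1/2$, and transient if $\gamma>1/2$.
\end{informal}

One cannot expect to prove this by approximating the dynamics with a stochastic billiard and computing a drift. At distance $x$, such an approximation neglects terms of relative size $x^{-\gamma}$, while the drift has relative size $x^{\gamma-1}$. For $\gamma\le 1/2$ the error is thus at least as large as the drift. Instead we use two exact symmetries, invariance of Liouville measure and time reversal, in an $L^2$ argument. Let $h$ be the conditional probability, given the past itinerary, that the particle leaves a long section of the table at its left end. There are three steps.
\begin{enumerate}[label=(\roman*)]
\item By a martingale identity, the Dirichlet energy of $h$ is at most a constant times the flux through the section.
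\item Up to an error that is integrable over the whole infinite table, $h$ depends on only boundedly many past collisions.
\item Functions with bounded memory obey a Poincar\'e inequality. They are close to functions of position alone, whose energy for the cosine law is controlled.
\end{enumerate}
These steps show that the flux is comparable to a capacity for the cosine law (Theorem~\ref{thm:flux}). A zero--one law completes the classification.

\begin{remarks}
(a) We assume no periodicity or stationarity. The result holds for every admissible wall, and the size of the discs does not tend to zero.

(b) Two features of the wall are used in an essential way. All the discs touch the same convex curve, which bounds the number of collisions in one encounter with the wall. The bumps are circular, which allows us to use semialgebraic geometry. We do not treat more general walls, or higher dimensions.
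\end{remarks}

Sections~\ref{sec:mot1} and~\ref{sec:mot2} describe earlier work. Section~\ref{sec:model} defines the model and states the results. Section~\ref{sec:optics} contains the geometrical estimates, Section~\ref{sec:flux} carries out steps (i)--(iii), and Section~\ref{sec:class} proves the classification. The appendices contain two analytic estimates that involve no dynamics.

\subsection{Motivation 1: Stochastic billiards}\label{sec:mot1}

Recurrence in generalized parabolic domains was classified for i.i.d.\ reflections in \cite{mvw}, and for Markovian reflections in \cite{dcmw}. In both cases the angles are bounded away from grazing. For unbiased reflections the critical exponent is $m/(1+2m)$, where $m$ is the stationary mean of the squared tangent of the reflection angle. Knudsen's cosine (or Lambertian) law has $m=\infty$, which led to the conjecture above; see \cite[\S3.2]{dcmw} and \cite[Open Problem~6.4.13]{mpw}.

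The argument for Markovian reflections comes from the microgeometry of the wall. In the model of Feres and Yablonsky \cite{fy}, the point at which the particle enters a microscopic cell is chosen afresh at each encounter. The resulting kernels preserve the cosine law, so they lie outside the scope of \cite{dcmw,mvw}. Their spectral gaps are studied in \cite{fz}, and limit theorems in straight channels are proved in \cite{cfz,bkt}. The cells of Bruin, Kolenbrander and Terhesiu \cite{bkt} have circular sides tangent to the channel, as ours do. In all these works, fresh randomness at each encounter is part of the model. Our purpose is to obtain the phase transition without it. Recurrence concerns infinite times, so it would not follow from convergence to a stochastic billiard as the roughness scale tends to zero.

The logarithm in our integral test reflects the superdiffusion of the cosine law in a planar channel \cite{bgt}. Reversibility of the cosine-law billiard, and its use to estimate crossing probabilities, appear in \cite{cpsv1,cpsv2}.

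\subsection{Motivation 2: Non-compact dispersing billiards}\label{sec:mot2}

For planar dispersing billiards of infinite measure, recurrence is known for periodic Lorentz gases \cite{conze,schmidt,sv}, for their finite modifications when the horizon is finite \cite{lenci03}, and for random Lorentz tubes \cite{cls}. It is also known for some aperiodic tables with long periodic stretches \cite{lt}, and for tables with infinite cusps \cite{lenci02,lpz}. Chernov and Dolgopyat \cite{cd} proved recurrence of the Galton board, where the scatterers are periodic. For general aperiodic tables the problem is described in \cite{cl} as largely open. We know of no earlier recurrence criterion for a dispersing billiard in a widening domain of the present kind.

Several of our tools adapt classical ideas. These are Sinai's continued fractions for wave fronts \cite{sinai}, Markov approximation of the itinerary \cite{bsc}, the principle that expansion prevails over cutting, and Hopf's argument; see \cite{cm} for all of them. Comparison of a non-reversible capacity with a reversible one is familiar for Markov chains under a sector condition \cite{gl}. Our theorem also has an analogue for hyperbolic manifolds, where the geodesic flow is conservative exactly when Brownian motion is recurrent \cite{sullivan}.

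\section{Billiards with a rough wall}\label{sec:model}

\subsection{Model formulation and construction}

We make the following assumption on the domain.
\begin{description}
\item[(G)] The function $g:\R_+\to\R_+$ is continuous and concave, $g(0)=0$, and $\partial\cD_g$ is a $C^1$ curve. For some $\eta>0$ we have $x^\eta\le g(x)\le x^{1-\eta}$ for all large $x$.
\end{description}
Let $z_j$, $j\in\Z$, be points in anticlockwise order along $\partial\cD_g$, and let $x_j$ be the horizontal coordinate of $z_j$. Let $B_j$ be the disc of radius $r_j$ that touches $\cD_g$ from the outside at $z_j$. For a constant $K\ge1$ and a scale $\rho>0$, the assumption on the wall is as follows.
\begin{description}
\item[(W$_{K,\rho}$)] For all $j$, $\ r_j\le K\rho$ and $\rho/K\le|z_{j+1}-z_j|\le(2-1/K)\min(r_j,r_{j+1})$.
\end{description}

Let $P$ be the unbounded convex polygon with edges $e_j=[z_j,z_{j+1}]$. The direction $\psi_j$ of $e_j$ is non-decreasing in $j$, with total increase $\pi$. Put $\kappa_j:=\psi_{j+1}-\psi_{j-1}$ and $\kappa:=\sup_j\kappa_j$. The unit tangent is uniformly continuous on $\partial\cD_g$, so $\kappa\to0$ as $\rho\to0$, uniformly over walls satisfying (W$_{K,\rho}$). We use the smallness of $\rho$ only to make $\kappa$ small.

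The tangents to $B_j$ at $z_j$ and to $B_{j+1}$ at $z_{j+1}$ make angles at most $\kappa_j$ with $e_j$. If both angles were zero, (W$_{K,\rho}$) would force the two circles to cross at a point where each has inclination in $(0,\pi/2)$ relative to $e_j$. By compactness, for small $\kappa$ they cross with inclinations in $[c,\pi/2-c]$, where $c=c(K)>0$. We call the two arcs joining this point to $z_j$ and $z_{j+1}$ \emph{mirrors}. They form a graph of bounded slope over $e_j$, and together with $e_j$ they enclose \emph{pocket~$j$}. The \emph{table} $Q$ is the union of $P$ and all the pockets. A trajectory is \emph{singular} at a point where it is tangent to a mirror or meets an endpoint of one. Almost no trajectory has such a point.

Put $\bu_\theta=(\cos\theta,\sin\theta)$. An oriented line with direction $\bu_\theta$ through the point $z$ has coordinates $(\theta,p)$, where $p=\langle z,(\sin\theta,-\cos\theta)\rangle$. Let $M$ be the set of oriented chords of $P$, with the Liouville measure $\mu=\ud\theta\,\ud p$. After traversing a chord $\xi$, the particle visits a pocket and then re-enters $P$ along a chord $T\xi$ (see Lemma~\ref{lem:pocket}). The map $T$ is invertible and preserves $\mu$. Reversal of orientation preserves $\mu$ and conjugates $T$ to $T^{-1}$. The billiard flow is a suspension over $T$.

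Let $j_0(\xi)$ be the pocket that $\xi$ leaves, and put $j_n=j_0\circ T^n$. The \emph{symbol} $\omega_n$ records $j_n$ and the sequence of mirrors hit during that visit. The \emph{past} is $(\omega_n)_{n\le0}$, the \emph{future} is $(\omega_n)_{n\ge1}$, and $\cF_n:=\sigma(\omega_k:k\le n)$. Since $\mu\{j_0=j\}=2|e_j|<\infty$, conditional expectations given any non-empty family of symbols are well defined. Norms $\|\cdot\|_1$ and $\|\cdot\|_2$ refer to $\mu$.

\subsection{Results}

\begin{theorem}\label{thm:main}
Suppose that \textup{(G)} holds, and let $K\ge1$. There is $\rho_0>0$ such that the following holds for every wall satisfying \textup{(W$_{K,\rho}$)} with $\rho\le\rho_0$.
\begin{enumerate}
\item If $\displaystyle\int^\infty\frac{\ud x}{g(x)^2\log x}=\infty$, then $T$ is conservative and ergodic. In particular, the billiard is recurrent, and almost every trajectory visits every pocket infinitely often.
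\item If $\displaystyle\int^\infty\frac{\ud x}{g(x)^2\log x}<\infty$, then the billiard is transient.
\end{enumerate}
\end{theorem}

For $0<a<b$, define the \emph{flux}
\[
\Phi(a,b):=\mu\bigl\{x_{j_0}\le a,\text{ and the first $n\ge1$ with $x_{j_n}\notin(a,b)$ has }x_{j_n}\ge b\bigr\}.
\]
The numbers $m_{ij}:=\mu\{j_0=i,\ j_1=j\}$ are symmetric in $i,j$. They are the conductances of the stochastic billiard in $P$ in which the particle leaves a uniform point of each edge that it hits, according to the cosine law. For $F:\Z\to\R$ put
\[
\cE(F):=\sum_{i,j}m_{ij}(F(i)-F(j))^2=\|F(j_1)-F(j_0)\|_2^2 .
\]
Let $\capa(a,b)$ be the minimum of $\cE(F)$ over those $F$ with $F(j)=1$ for $x_j\le a$ and $F(j)=0$ for $x_j\ge b$.

\begin{theorem}\label{thm:flux}
For each table as in Theorem~\ref{thm:main} there is $C_Q<\infty$ such that, for all $0<a<b$,
\[
C_Q^{-1}\capa(a,b)-1\le\Phi(a,b)\le C_Q\bigl(\capa(a,b)+\capa(a,b)^{1/2}\bigr).
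\]
\end{theorem}

The capacity is estimated in Appendix~\ref{app:cap}, with the following result.

\begin{proposition}\label{prop:cap}
Uniformly over large $a$ and $b\ge8a$,
\[
\frac1{\capa(a,b)}\asymp\int_a^b\frac{\ud x}{g(x)^2\log x}.
\]
\end{proposition}

\begin{example}
For $g(x)=x^\gamma$ with $\gamma>1/2$, the flux of trajectories that leave $\{x\le a\}$ for ever has exact order $a^{2\gamma-1}\log a$ as $a\to\infty$. The parabola $g(x)=\sqrt x$ is only just recurrent: a profile $g(x)\asymp\sqrt x\,(\log\log x)^\beta$ satisfying (G) is recurrent if and only if $\beta\le1/2$.
\end{example}

\section{Proofs of the geometrical estimates}\label{sec:optics}

We dilate the table so that $\rho=1$; the growth bounds in (G) then hold up to constants. Positive constants $c,C$ depend only on $K$. The constants implicit in $\lesssim$, $\asymp$ and $O(\cdot)$ may also depend on the table and on any integers that have been fixed. We choose, in this order and in terms of $K$ only, a small $c_0$ (used in Section~\ref{sec:poincare}), a large $A$, and a small upper bound for $\kappa$. The constants $c,C$ do not depend on $A$.

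\subsection{Pockets and chords}

Put $\tau_{ij}:=1+\dist(e_i,e_j)$ and $L_j:=2+x_j$. For a chord between $e_i$ and $e_j$, let $s_i$ and $s_j$ be the sines of the angles that it makes with these edges. By convexity,
\begin{equation}\label{eq:count}
\#\{j:\tau_{ij}\le t\}\le Ct,\qquad \#\{j:L_j\le t\}\lesssim t .
\end{equation}
For $i>j$, the distance from $e_i$ to the line containing $e_j$, and the distance from $e_j$ to the line containing $e_i$, are respectively
\begin{equation}\label{eq:dist}
\sum_{j<k<i}|e_k|\sin(\psi_k-\psi_j)\quad\text{and}\quad\sum_{j<k<i}|e_k|\sin(\psi_i-\psi_k).
\end{equation}
If $\psi_i-\psi_j>\pi/2$, both are at least $c/\kappa$. Otherwise, projection on the direction $(\psi_i+\psi_j)/2$ gives $\dist(e_i,e_j)\ge c(i-j-1)$. Hence non-adjacent edges, and distinct vertices, are at least $c$ apart. A chord from $e_j$ to $e_i$ has direction in $[\psi_j,\psi_i]$, so we also get
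\begin{equation}\label{eq:sines}
\max(s_i,s_j)\le|\psi_i-\psi_j|\le C\kappa\tau_{ij}.
\end{equation}

When a line meets a mirror of radius $r$ at angle $\varphi$ to the normal, the \emph{focal length} there is $f:=\frac12r\cos\varphi$.

\begin{lemma}\label{lem:pocket}
\begin{enumerate}
\item Each visit to a pocket has at least one and at most $C$ collisions.
\item Let a segment in $Q$ start on a mirror of pocket $i$, cross $P$, and end on a mirror of pocket $j$. Its length $\tau$ is at least $c\tau_{ij}$. The focal length at its end in pocket $j$ is at most $C\sqrt{s_j+\kappa_j}$. At both ends,
\[
f/\tau\le\eps_{ij}:=C\min(\sqrt\kappa,\,1/\tau_{ij}).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Draw $e_j$ horizontally, with the pocket below it.

(a) The particle enters moving downwards, so it must collide. A flight between the two mirrors is a chord of a graph of bounded slope. Its horizontal velocity therefore has modulus at least $c$, and the sign alternates. So each collision except the first and last changes the velocity by at least $2c$, along a normal whose vertical component is at least $c$. The vertical velocity increases by at least $2c^2$ each time.

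(b) The endpoint has depth at most $Cs_j$ below $e_j$. If the mirror has inclination $\beta$ there, this depth is at least $r(\cos\kappa_j-\cos\beta)$. Thus $\beta\le C\sqrt{s_j+\kappa_j}$, and $\cos\varphi\le s_j+\beta$ gives the bound on $f$. The same argument applies at the other end. Clearly $\tau\ge\dist(e_i,e_j)$. If this distance is at most $1$, then \eqref{eq:sines} gives $\beta\le C\sqrt\kappa$ at both ends. The two endpoints lie on distinct discs, and so within $C\sqrt\kappa$ of distinct vertices, whence $\tau\ge c$. Finally, $f\le C\min(1,\sqrt{\kappa\tau_{ij}})$ by \eqref{eq:sines}.
\end{proof}

We consider only pairs $(i,j)$ that are joined by chords. Let $J_{ij}$ be the closed interval of directions of the chords from $e_i$ to $e_j$. Call the pair \emph{good} if all of its chords satisfy $\tau_{ij}\min(s_i,s_j)\ge A$. In that case
\begin{equation}\label{eq:J}
|J_{ij}|\le C/\tau_{ij}\le CA^{-1}\min(s_i,s_j).
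\end{equation}
So $s_i$ and $s_j$ vary by a factor of at most $2$ over the chords of a good pair, and we may evaluate them on any one. Moreover, $m_{ij}$ lies between two constant multiples of $s_is_j/\tau_{ij}$.

To recognize good pairs from one end, put $n(t):=\lceil A^2/t\rceil$ and
\[
\alpha_j:=\sup\{t\in(0,1]:\psi_{j+n(t)}-\psi_{j-n(t)}\ge t/2\}.
\]

\begin{lemma}\label{lem:alpha}
\begin{enumerate}
\item If some chord of the pair $(i,j)$ has $s_j>\alpha_j$, then the pair is good.
\item We have $\kappa_j\le\alpha_j\le3A\sqrt\kappa$, and $\sup_i\sum_j\sqrt{\alpha_j}/\tau_{ij}\le CA^{1/2}\kappa^{1/12}$.
\item We have $\sum_j\alpha_j^2<\infty$, and good pairs satisfy $\tau_{ij}\gtrsim L_j^\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Say $i>j$, and put $t=s_j$ and $n=n(t)$. Then $\psi_{j+n}-\psi_j<t/2$, while $\psi_i-\psi_j\ge t$, so $i>j+n$. It suffices to show that both distances in \eqref{eq:dist} exceed $CA$. This is clear if $\psi_i-\psi_j>\pi/2$. Otherwise the chord has length at least $cn$, so the first distance is at least $cnt-C$. The second is at least $cn\sin(t/2)$. Since $nt\ge A^2$, both are large enough.

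(b) The value $t=2\kappa_j$ satisfies the inequality defining $\alpha_j$. Any $t$ satisfying it has $t/2\le2n(t)\kappa\le4A^2\kappa/t$. This proves the first claim. The inequality holds for all $t<\alpha_j$, and summing it over $j$ gives
\begin{equation}\label{eq:weak}
\#\{j\in[k,l]:\alpha_j>t\}\le8A^2t^{-2}(\psi_{l+n(t)}-\psi_{k-n(t)}).
\end{equation}
Hence $\sum_j\alpha_j^3\le CA^2\sup_j\alpha_j\le CA^3\sqrt\kappa$. Now use \eqref{eq:count} and H\"older's inequality with exponents $6$ and $6/5$.

(c) On the upper or lower wall, $\psi$ varies by $O(L^{-\eta})$ in the region $x\ge L/2$. Apply \eqref{eq:weak} for $t\ge L^{-3/4}$. It shows that the $j$ with $x_j\in[L,2L]$ contribute $O(L^{-1/2}+L^{-\eta}\log L)$ to $\sum\alpha_j^2$. This is summable over dyadic $L$. Finally, let $(i,j)$ be good, with $L_j$ large and $\tau_{ij}\le L_j/3$. If the edges are on opposite walls, then $\tau_{ij}\gtrsim L_j^\eta$ by (G). If they are on the same wall, then $A\le\tau_{ij}|\psi_i-\psi_j|\lesssim\tau_{ij}L_j^{-\eta}$.
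\end{proof}

Call $(i,j)$ \emph{steep at $j$} if all of its chords have $s_j>\alpha_j$, and \emph{steep} if it is steep at both ends. By Lemma~\ref{lem:alpha}(a) and \eqref{eq:J}, all chords of a pair that is not steep at $j$ have $s_j\le2\alpha_j$. Therefore
\begin{equation}\label{eq:nonsteep}
\sum_{(i,j)\text{ not steep}}m_{ij}\le C\sum_j\alpha_j^2<\infty .
\end{equation}

\subsection{Fronts and strips}

We measure position along a line of direction $\theta$ by $\langle z,\bu_\theta\rangle$. For a family of lines $p=W(\theta)$, the \emph{focal point}, where infinitesimally close lines meet, has position $W'(\theta)$.

A \emph{front} is a continuous one-parameter family of rays crossing an edge, no two of which meet beyond that edge. It is a monotone curve in the coordinates (point of the edge, direction), and so is Lipschitz. A \emph{beam} is the front of all rays with a given direction that enter a given pocket. A \emph{fan at $i$} is a Lipschitz family $p=W(\theta)$ of rays leaving pocket $i$ with $|W'(\theta)-\langle z_i,\bu_\theta\rangle|\le C_0$. Here $C_0$ is $K$ plus the supremum of the diameters of the pockets. The \emph{size} of a fan is the length of its interval of directions, and is at most $\pi$. A fan \emph{sweeps} $e_j$ if its rays cover the interior of $e_j$.

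We use the mirror equation \cite[Ch.~3]{cm} in the following form. Suppose that the focal point is at distance $R\in[0,\infty]$ before a collision with focal length $f$. After the collision it is at distance
\[
f\parallel R:=fR/(f+R)
\]
behind the collision point. The transverse width element is unchanged, and the angle element is multiplied by $1+R/f$.

For a word $w$ of $n=|w|$ symbols, with pockets $j_1,\dots,j_n$, put $\lambda_w:=\prod_{k<n}\eps_{j_kj_{k+1}}$. Write $w|k$ for its first $k$ symbols, and $\theta_k$ for the direction of $T^k\xi$.

\begin{lemma}\label{lem:front}
Consider a front entering a pocket.
\begin{enumerate}
\item Only countably many of its rays are singular. The rays that follow a given word $w$ of length $n$ without singularity form an interval. On this interval each collision point and each angle of incidence is monotone. Its image under $T^n$ is both a front and a fan.
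\item For $k\ge1$ we have $|\ud\theta_k/\ud\theta_{k+1}|\le f/\tau\le\eps_{j_kj_{k+1}}$, where $\tau$ is the length of the flight into visit $k+1$ and $f$ is the focal length at its end. Hence $|\ud\theta/\ud\theta_n|\le\lambda_w$, and for a beam $|\ud p/\ud\theta_n|\le K\lambda_w$.
\end{enumerate}
Moreover, if two chords share a past word $v$ and a future word $w$, their directions differ by at most $\pi\max(\lambda_v,\lambda_w)$.
\end{lemma}

\begin{proof}
The pockets and $P\cup\{\infty\}$ are topological discs. Suppose that the initial points of disjoint cross-cuts of a disc move monotonically along a boundary arc. Then their final points move monotonically along the rest of the boundary. So the rays that next reach a given mirror or edge form an interval, and singular rays occur only at the ends of such intervals. A convex mirror reflects non-crossing rays into non-crossing rays, with monotone angle of incidence. Induction gives (a), since after each collision the focal point is at most $K/2$ behind the mirror. Part (b) follows from the mirror equation, in which $R\ge\tau$, and Lemma~\ref{lem:pocket}.

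Two chords from $e_i$ to $e_j$ cannot, when extended, cross both beyond $e_j$ and behind $e_i$. If they do not cross beyond $e_j$, the pencil of lines between them is a front entering pocket $j$. By (a), all its rays follow $w$, and (b) gives the bound. In the other case, reverse time.
\end{proof}

For a word $w$ starting in pocket $j$, let the \emph{strip} $R_w$ be the open set of lines that enter pocket $j$ and follow $w$ without singularity. By Lemma~\ref{lem:front},
\[
R_w=\{b_w(\theta)<p<b_w(\theta)+\ell_w(\theta)\},\qquad 0\le\ell_w\le\pi K\lambda_w .
\]
The graphs of $b_w$ and $b_w+\ell_w$ over $\{\ell_w>0\}$ are the \emph{sides} of the strip.

Let $z$ be a point of a trajectory that comes after exactly $l$ collisions. By the mirror equation in reverse time, a family of trajectories that focuses at $z$ has initial focal position
\begin{equation}\label{eq:cf}
\sigma(z)=t+f_1\parallel\bigl(\tau_1+f_2\parallel(\tau_2+\dots+f_l\parallel\tau_l)\bigr).
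\end{equation}
Here $t$ is the position of the first collision, $f_1,f_2,\dots$ are the focal lengths, and $\tau_1,\tau_2,\dots$ are the subsequent flight lengths, the last one measured up to $z$. If $l=0$, then $\sigma(z)$ is the position of $z$. Let $\sigma_k$ be the value of $\sigma$ at the first collision point of visit $k$. The partial derivatives of $f\parallel R$ in $f$ and $R$ lie in $[0,1]$, and the latter is at most $(f/R)^2$. So each flight from a pocket $i$ to a pocket $j$ damps the influence of everything from that flight onwards by $\eps_{ij}^2$. In particular, since $f\parallel R\le K$,
\begin{equation}\label{eq:depth}
|\sigma(z)-\sigma_k|\le C\lambda_{w|k}^2\quad\text{if $z$ is on a mirror, and is met in visit $k$ or later.}
\end{equation}

For words of a fixed length, the strips, the functions $\sigma_k$ and the derivatives $\ud p/\ud\theta_k$ form finitely many semialgebraic families. The variables are $(\bu_\theta,p)$, and the parameters are the vertices, centres and radii of the pockets involved. We use the following consequence of cell decomposition \cite[Chs.~3 and~7]{vdd}.
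\begin{description}
\item[(S)] In a semialgebraic family of functions of one variable, the number of intervals of monotonicity is bounded. In a semialgebraic family of planar sets, each boundary is a union of boundedly many points and monotone $C^1$ arcs.
\end{description}

The next estimate is our substitute for absolute continuity of the stable foliation.

\begin{proposition}\label{prop:parallax}
Fix a pocket $j$, and consider words starting there.
\begin{enumerate}
\item The function $\ell_w$ is Lipschitz. The sides of $R_w$ are continuous and piecewise $C^1$. Their focal points lie on or beyond $e_j$, and their slopes are within $C_0$ of $\langle z_j,\bu_\theta\rangle$. Where a side lies in $R_{w|k}$, its slope is within $C\lambda_{w|k}^2$ of $\sigma_k$.
\item For every $n$ and almost every $\theta$, $\ \sum_{|w|=n}|\ell_w'(\theta)|\le C$.
\end{enumerate}
\end{proposition}

\begin{proof}
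(a) Each point of $\partial R_w$ whose direction is not parallel to $e_j$ defines a limiting trajectory, which must be singular. Split this part of the boundary into finitely many points and $C^1$ arcs, so that along each arc the first singularity has a fixed type and occurs at a fixed stage. Along an arc, the trajectories pass through a fixed endpoint of a mirror, or are tangent to a fixed mirror. In both cases they focus at the singular point $z$. The arc therefore has the finite slope $\sigma(z)$. In particular, $\partial R_w$ contains no segment on which $\theta$ is constant. Hence the sides are continuous, and $\ell_w$ tends to $0$ at the ends of each component of $\{\ell_w>0\}$. The slope bounds follow from \eqref{eq:cf} and \eqref{eq:depth}, and they show that $\ell_w$ is Lipschitz.

(b) Fix $\theta$ outside the countable set at which some side is not smooth. Let $I_w$ be the section of $R_w$ at $\theta$. Then $\ell_w'(\theta)$ is the difference of the slopes at the two endpoints of $I_w$. Suppose that an endpoint is first singular in visit $k$. Then it is also an endpoint of $I_{w|k}$, and by \eqref{eq:depth} its slope is within $C\lambda_{w|k}^2$ of the limiting value of $\sigma_n$. For a word $w'$ of length $k$, each endpoint of $I_{w'}$ arises in this way from at most one extension $w$ of length $n$. Thus
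\[
\sum_{|w|=n}|\ell_w'(\theta)|\le\sum_{|w|=n}\operatorname{Var}_{I_w}\sigma_n+C\sum_{k\le n}\sum_{|w'|=k}\lambda_{w'}^2 ,
\]
where $\operatorname{Var}$ denotes total variation.

Assign to visit $k$ its focal lengths, its internal flight lengths, and the length of the flight into it (or $t$, if $k=1$). The derivative of $\sigma_n$ in each of these parameters is at most $\lambda_{w|k}^2$. Each parameter has variation at most $C$ on the whole of $I_{w|k}$, by the monotonicity in Lemma~\ref{lem:front}(a). Since the intervals $I_w$ are disjoint, the first sum on the right obeys the same bound as the second. Finally, $\sum_j\eps_{ij}^2\le C\sqrt\kappa$ by \eqref{eq:count}, and each pocket has at most $C$ symbols. So $\sum_{|w'|=k}\lambda_{w'}^2\le C2^{-k}$ for small $\kappa$.
\end{proof}

\subsection{Product structure}

Let $\pi_{j,\theta}$ be the law of the future under the measure $\ud p$ on the beam of direction $\theta$ entering pocket $j$. It gives mass $\ell_w(\theta)$ to the cylinder $[w]$. For a closed interval $J$ of entering directions, define
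\[
\nu_{j,J}[w]:=\lim_{n\to\infty}\sum_{w'}\min_J\ell_{w'},\qquad O_{w,J}:=\lim_{n\to\infty}\sum_{w'}\osc_J\ell_{w'},
\]
where $w'$ runs over the extensions of $w$ of length $n$. Both limits are monotone. By dominated convergence and Kolmogorov's extension theorem, $\nu_{j,J}$ is a measure on futures. It is dominated by $\pi_{j,\theta}$ for each $\theta\in J$. The definitions and Proposition~\ref{prop:parallax}(b) give
\begin{equation}\label{eq:deficit}
\nu_{j,J}[w]\ge\max_J\ell_w-O_{w,J},\qquad\sum_{|w|=n}O_{w,J}\le C|J|.
\end{equation}
Time reversal gives corresponding objects for the past of lines leaving a pocket. We mark these with a bar: $\bar R_v$, $\bar b_v$, $\bar\ell_v$, $\bar\pi_{i,\theta}$, $\bar\nu_{i,J}$.

We shall use an elementary observation. Suppose that a curve $p=W(\theta)$ passes from above a strip of width $\ell(\theta)>0$ to below it. Suppose also that the slopes of both sides exceed $W'$ by amounts in $[D_-,D_+]\subset(0,\infty)$. Then the set of $\theta$ for which the curve is inside the strip has length between
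\begin{equation}\label{eq:cross}
\min\ell/D_+\quad\text{and}\quad\max\ell/D_- .
\end{equation}

For a good pair, put $\nu_{ij}:=\nu_{j,J_{ij}}$ and $\bar\nu_{ij}:=\bar\nu_{i,J_{ij}}$.

\begin{lemma}\label{lem:product}
Let $(i,j)$ be good. Then $\nu_{ij}$ and $\bar\nu_{ij}$ have masses at least $cs_j$ and $cs_i$ respectively, and the following hold.
\begin{enumerate}
\item If a fan at $i$ sweeps $e_j$, its part that meets $e_j$ has size at most $Cs_j/\tau_{ij}$. Under $\ud\theta$ on this part, the law of the future dominates $c\,\nu_{ij}/\tau_{ij}$.
\item Under $\mu$ on $\{j_0=i,\ j_1=j\}$, the joint law of past and future dominates $c\,\bar\nu_{ij}\otimes\nu_{ij}/\tau_{ij}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The beam has width $|e_j|s_j$, so the mass bounds follow from \eqref{eq:deficit} and \eqref{eq:J}. On $J_{ij}$, the sides of any strip at $j$ have slopes exceeding that of a fan at $i$ by an amount in $[\tau_{ij}/2,2\tau_{ij}]$. The same holds for the set of all lines meeting $e_j$. Apply \eqref{eq:cross} to this set, and to each $R_w$ with $\min_{J_{ij}}\ell_w>0$. This proves (a) on cylinders, and hence on all measurable sets.

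For (b), note that $\bar R_v$ contains the fans $p=\bar b_v(\theta)+y$, $\theta\in J_{ij}$, for $0<y<\min_{J_{ij}}\bar\ell_v$. A fan at $i$ that is defined on all of $J_{ij}$ sweeps $e_j$. Apply (a) and integrate over $y$.
\end{proof}

\section{Proof of the flux comparison}\label{sec:flux}

\subsection{Bounded memory}

Put $q:=4/\eta$ and $\zeta:=\eta/q$. Call $\xi$ \emph{$n$-tame} if the pairs $(j_k,j_{k+1})$, $|k|\le n$, are steep, and $L_{j_k}\le L_{j_l}^q$ for all $k,l\in[-n,n+1]$. For such $\xi$, Lemma~\ref{lem:alpha}(c) gives
\begin{equation}\label{eq:tame}
\eps_{j_kj_{k+1}}\lesssim L_{j_l}^{-\zeta}\qquad(|k|,|l|\le n).
\end{equation}

\begin{lemma}\label{lem:tame}
For each $n$, the chords that are not $n$-tame have finite total measure.
\end{lemma}

\begin{proof}
By \eqref{eq:nonsteep}, invariance and time reversal, it suffices to show that $\sum_j\mu\{j_1=j,\ L_{j_l}>L_j^q\}<\infty$ for each fixed $l\geq 1$. Let $L=L_j$ be large. On this event there is a first $k<l$ with $L_{j_{k+1}}\ge\max(L^{q/2},2L_{j_k})$, and up to visit $k$ all the $L_{j_i}$ are at most $2^lL^{q/2}$. By (G), the direction $\theta_k$ is within $O(L^{-q\eta/2})=O(L^{-2})$ of the horizontal. By Lemma~\ref{lem:front}(b), the rays of a beam that do this after a given word $w$ of length $k$ have width $O(\lambda_wL^{-2})$. By \eqref{eq:count}, the sum of $\lambda_w$ over the possible words is $O((\log L)^l)$. So the $j$th term is $O(L_j^{-2}(\log L_j)^l)$, which is summable.
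\end{proof}

\begin{proposition}\label{prop:memory}
There is $n\in\N$ such that, uniformly over functions $Y:M\to[0,1]$ of the future,
\[
\bigl\|\Exp[Y\mid\cF_0]-\Exp[Y\mid\omega_{1-n},\dots,\omega_0]\bigr\|_1\lesssim1 .
\]
\end{proposition}

\begin{proof}
Fix $k$ with $(k-1)\zeta\ge1$, and then $m>k$ with $(m-1)\zeta\ge qk+5$. For $\xi\in M$, let $v$ and $w$ be its past and future words of length $m$, and put $[v,w]:=\bar R_v\cap R_w$. Let $\Delta(\xi)$ be the infimum of those $\Delta\in[0,1]$ for which the joint law of past and future, conditional on $[v,w]$, dominates $1-\Delta$ times a product probability measure. We claim that
\begin{equation}\label{eq:claim}
\int\Delta\,\ud\mu<\infty .
\end{equation}

Assume this for the moment. Given such a product measure, let $y$ be the mean of $Y\circ T^m$ under its second factor. The conditional integral of $Y\circ T^m-y$ against any function of the past bounded by $1$ is at most $\Delta$. So, conditionally on $[v,w]$, the function $\Exp[Y\circ T^m\mid\cF_m]$ is within $\Delta$ of $y$ in $L^1$, and hence within $2\Delta$ of its own mean. Summing over $v,w$ proves the proposition with $n=2m$.

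To prove \eqref{eq:claim} we may discard sets of finite measure. So let $\xi=(\theta,p)$ be $m$-tame, put $i=j_0$ and $j=j_1$, and suppose that $L:=\max(L_i,L_j)$ is large. Put $\delta:=L^{-qk-4}$ and $J:=[\theta-\delta,\theta+\delta]$. By \eqref{eq:tame}, $\lambda_v,\lambda_w\lesssim\delta/L$. By Lemma~\ref{lem:front}, both strips have width at most $\delta/2$, and all chords in $[v,w]$ have direction in $J$.

\emph{The widths are nearly constant.} Put $\Delta^+(\xi):=O_{w,J}/\ell_w(\theta)$, and define $\Delta^-$ in the same way from the past. Note that $\delta\le L_j^{-qk-4}$. Integrating first over $p$, and using \eqref{eq:deficit}, we find that the integral of $\Delta^+$ over the chords under consideration with $j_1=j$ is at most $CL_j^{-qk-4}$. So $\Delta^+$ is integrable, and likewise $\Delta^-$. We may assume that both are less than $1$. Then both strips have positive width throughout $J$.

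\emph{The slopes are nearly constant.} Take the origin at $z_j$, so that $|\sigma_k|\le C$. The part of $R_w$ over $J$ lies within $C\delta$ of $\xi$. For tame chords entering pocket $j$, there are $O(L_j^{qk})$ possible words of length $k$. Divide the strip of each into $O(L_j^2)$ cells, according to the integer part of $L_j^2\sigma_k$. By (S), the points within $CL_j^{-qk-4}$ of the boundary of some cell have total measure $O(L_j^{-2})$. This is summable over $j$, so we discard these points. The closure of the part of $R_w$ over $J$ then lies in one cell.

Now $\lambda_{w|k}^2\lesssim L_j^{-2}$. So by Proposition~\ref{prop:parallax}(a), the sides of $R_w$ and of all its sub-strips have slopes within $O(L_j^{-2})$ of one constant over $J$. Argue in the same way for the past, with origin $z_i$. Passing to a common origin adds $\langle z_j-z_i,\bu_\theta\rangle$ to the differences of slopes, and this varies by $O(\delta\tau_{ij})$ over $J$. Thus all differences between future and past slopes lie in an interval $[D,(1+\Delta^0)D]$, with $D\ge\tau_{ij}/2\ge1$ and $\Delta^0\lesssim L_i^{-2}+L_j^{-2}$. The function $\Delta^0$ is integrable.

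\emph{Conclusion.} The two strips meet at $\xi$, so they cross completely over $J$. Apply \eqref{eq:cross} to translates of the sides of past strips, as in Lemma~\ref{lem:product}(b). On $[v,w]$, the joint law of past and future under $\mu$ dominates the restriction of $\bar\nu_{i,J}\otimes\nu_{j,J}/((1+\Delta^0)D)$. Also $\mu[v,w]\le\max_J\bar\ell_v\,\max_J\ell_w/D$. By \eqref{eq:deficit},
\[
1-\Delta\ge(1-\Delta^-)(1-\Delta^+)/(1+\Delta^0).
\]
So $\Delta\le\Delta^-+\Delta^++\Delta^0$, which proves \eqref{eq:claim}.
\end{proof}

\subsection{Poincar\'e inequalities}\label{sec:poincare}

Let $H^-$ be a function of the past and $H^+$ a function of the future, both with values in $[0,1]$. For a good pair, let $\bar G_{ij}$ be the mean of $H^-$ under $\bar\nu_{ij}$, and $G_{ij}$ the mean of $H^+$ under $\nu_{ij}$. Both measures are normalized for this purpose.

\begin{proposition}\label{prop:local}
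There is $F:\Z\to[0,1]$ such that
\[
\sum_{(i,j)\text{ steep at }j}m_{ij}\bigl(|G_{ij}-F(j)|^2+|G_{ji}-F(j)|^2\bigr)\le C\|H^--H^+\|_2^2+C\|H^--H^+\circ T\|_2^2 .
\]
\end{proposition}

\begin{proof}
Lemma~\ref{lem:product}(b) and Jensen's inequality give
\begin{equation}\label{eq:pair}
\sum_{(i,j)\text{ good}}m_{ij}|\bar G_{ij}-G_{ij}|^2\le C\|H^--H^+\|_2^2 .
\end{equation}
Fix $j$ and draw the pocket as in Figure~\ref{fig}. Write incoming directions as $(\cos\phi,-\sin\phi)$ and outgoing directions as $(\cos\phi',\sin\phi')$, with $\phi,\phi'\in(0,\pi)$. The chords through the midpoint of $e_j$ with these directions come from an edge $i=i(\phi)$ and go to an edge $k=k(\phi')$. Put $s:=\min(\sin\phi,\sin\phi')$ and
\begin{equation}\label{eq:R}
\cR:=\{(\phi,\phi'):c_0\sqrt s<|\phi-\phi'|<2c_0\sqrt s\}.
\end{equation}
Let $(\phi,\phi')\in\cR$ with $s>\alpha_j$, so that $(i,j)$ and $(j,k)$ are good. We claim that, under $\mu$ on $\{j_0=i,\ j_1=j,\ j_2=k\}$, the joint law of $(\omega_n)_{n\le0}$ and $(\omega_n)_{n\ge2}$ dominates
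\begin{equation}\label{eq:triple}
c\sqrt s\;\bar\nu_{ij}\otimes\nu_{jk}/(\tau_{ij}\tau_{jk}).
\end{equation}

By symmetry suppose that $\beta_1:=(\phi'-\phi)/2>0$. Both $\sin\phi$ and $\sin\phi'$ are at most $2\sqrt s$. So \eqref{eq:J} gives $|J_{ij}|,|J_{jk}|\le\beta_1/4$ when $A$ is large. Let $\Gamma$ be the arc of the right-hand mirror on which the inclination $\beta$ lies in $[\beta_1/2,3\beta_1/2]$. All of these inclinations occur, because $\beta_1\le c_0$ and $\beta_1/2\ge c_0\sqrt{\kappa_j}/4\ge\kappa_j$. The arc lies within $Cc_0$ of $z_{j+1}$, at depth at most $Cc_0^2s$. So for small $c_0$, any ray that leaves $\Gamma$ outwards and rises with sine at least $s/2$ reaches $e_j$ before it can meet the other mirror. This applies to reversed incoming rays with direction in $J_{ij}$, and to outgoing rays with direction in $J_{jk}$.

A fan at $i$ defined on $J_{ij}$ therefore reaches every point of $\Gamma$ directly. A ray of the fan with incoming angle $\tilde\phi$ is reflected at inclination $\beta$ to the outgoing angle $\tilde\phi+2\beta$. As $\beta$ varies, these angles cover $[\phi'-\beta_1/2,\phi'+\beta_1/2]$, and hence all of $J_{jk}$. Thus the reflected rays contain a fan at $j$ that sweeps $e_k$. Moreover $\tilde\phi+\beta\in[\phi+\beta_1/4,\phi'-\beta_1/4]$, so the focal length $\frac12r\sin(\tilde\phi+\beta)$ is at least $c\sqrt s$. The reflection therefore expands angles by a factor at most $C\tau_{ij}/\sqrt s$. Now apply Lemma~\ref{lem:product}(a) to the reflected fan, and integrate over the fans $\bar b_v+y$ as before. This gives \eqref{eq:triple}.

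The set of $\phi$ with a given value of $i(\phi)$ has length comparable to $s_i/\tau_{ij}$, and similarly for $\phi'$. So \eqref{eq:triple}, the mass bounds of Lemma~\ref{lem:product} and Jensen's inequality yield
\[
\iint_{\cR\cap\{s>\alpha_j\}}|\bar G_{i(\phi)j}-G_{jk(\phi')}|^2\sqrt s\,\ud\phi\,\ud\phi'\le C\int_{\{j_1=j\}}|H^--H^+\circ T|^2\,\ud\mu .
\]
By Lemma~\ref{lem:angle} below, there is $F(j)\in[0,1]$ for which the left-hand side is at least
\[
c\sum_{i:\,(i,j)\text{ steep at }j}m_{ij}\bigl(|\bar G_{ij}-F(j)|^2+|G_{ji}-F(j)|^2\bigr).
\]
Sum over $j$ and use \eqref{eq:pair}.
\end{proof}

\begin{proposition}\label{prop:poincare}
Fix $n$. For every function $H:M\to[0,1]$ of $\omega_{1-n},\dots,\omega_0$, there is $F:\Z\to[0,1]$ with
\[
\|H-F(j_0)\|_2^2+\cE(F)\lesssim1+\|H\circ T-H\|_2^2 .
\]
\end{proposition}

\begin{proof}
Write $\Theta$ for the right-hand side and $H_k:=H\circ T^k$, so that $\|H_k-H_l\|_2^2\le(k-l)^2\Theta$. Apply Proposition~\ref{prop:local} with $H^-=H$ and $H^+=H_n$. Together with \eqref{eq:nonsteep}, it gives $F$ with
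\begin{equation}\label{eq:F}
\sum_{(i,j)\text{ steep}}m_{ij}|G_{ij}-F(i)|^2+\cE(F)\lesssim\Theta .
\end{equation}
It remains to compare $H$ with $G$.

Given $\xi$ and $k\ge n$, consider the interval of rays in the beam of $\xi$ that share its future word $w$ of length $k$. Its image under $T^k$ is a fan. On this fan, the image of $\ud p$ has density $\varrho_w=|\ud p/\ud\theta_k|$. Call $\xi$ \emph{regular at time $k$} if the fan sweeps $e_{j_{k+1}}$, and $\sup\varrho_w\le2\inf\varrho_w$ on the part that meets this edge.

Suppose that $\xi$ is regular at time $k$ and that $(j_k,j_{k+1})$ is steep. Let $I$ be the interval of rays in the beam that share $w$ and $j_{k+1}$. The function $H_k$ is constant on $I$. By Lemma~\ref{lem:product}(a), the law of $(\omega_l)_{l>k}$ under the uniform distribution on $I$ dominates $c$ times the normalization of $\nu_{j_kj_{k+1}}$. Hence
\[
|H_k-G_{j_kj_{k+1}}|^2\le\frac C{|I|}\int_I|H_k-H_{k+n}|^2\,\ud p\quad\text{on }I.
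\]
Integrate over all such intervals and all beams, and use \eqref{eq:F}. Since $\|F(j_k)-F(j_0)\|_2^2\le k^2\cE(F)$, we find that the integral of $|H-F(j_0)|^2$ over all such $\xi$ is $\lesssim\Theta$, for each fixed $k$.

Fix $N$ with $(N-n)\zeta\ge qn+2$. Let $Z$ be the set of $N$-tame chords that are not regular at any time $k\in[n,N)$. By Lemma~\ref{lem:tame}, it now suffices to prove that $\mu(Z)<\infty$. Fix a beam entering pocket $j$, and put $L=L_j$. Let $S_k$ be the sum of $\sup\varrho_w$ over the words $w$ of length $k$ that are followed by some ray of the beam in $Z$. Counting words gives $S_n\lesssim L^{qn}$.

The fan of a word $w$ sweeps all but at most two of the edges that it meets. If it sweeps an edge but regularity fails there, then on that part of the fan the supremum of $\varrho_w$ is at most twice its oscillation. So the sum of these suprema, over all the edges where regularity fails, is at most $2\sup\varrho_w+2\operatorname{Var}\varrho_w$. By (S), this is $\lesssim\sup\varrho_w$. Each edge gives at most $C$ next symbols. By Lemma~\ref{lem:front}(b) and \eqref{eq:tame}, the next visit multiplies the density by $O(L^{-\zeta})$. Therefore $S_{k+1}\lesssim L^{-\zeta}S_k$ for $n\le k<N$, and $S_N\lesssim L^{-2}$. The rays of the beam that lie in $Z$ have total width at most $\pi S_N$. Integrating over directions gives $\mu(Z)\lesssim\sum_jL_j^{-2}<\infty$.
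\end{proof}

\subsection{Flux and capacity}

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
Put $\mathcal A=\{j:x_j\le a\}$, $\mathcal B=\{j:x_j\ge b\}$ and $\Phi=\Phi(a,b)$. Let $Y$ be the indicator that $(j_n)_{n\ge1}$ visits $\mathcal A$ before $\mathcal B$. It is a function of the future, and its support has finite measure. Almost every trajectory leaving $\mathcal A$ visits $\mathcal A\cup\mathcal B$ again. Indeed, the exceptional set has disjoint forward images, all contained in a set of finite measure.

The difference $Y-Y\circ T$ vanishes unless $j_1\in\mathcal A\cup\mathcal B$. On $\{j_1\in\mathcal A\}$ it is the indicator of a set of measure $\Phi$. On $\{j_1\in\mathcal B\}$ it is minus the indicator of a set. That set also has measure $\Phi$, since the total integral is zero. Thus $\|Y-Y\circ T\|_1=2\Phi$.

Put $h_k:=\Exp[Y\mid\cF_k]$. Then $h_0\circ T=\Exp[Y\circ T\mid\cF_1]$, so $\|h_1-h_0\circ T\|_2^2\le\|h_1-h_0\circ T\|_1\le2\Phi$. By orthogonality and invariance,
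\[
\|h_1-h_0\|_2^2=\|h_1\|_2^2-\|h_0\circ T\|_2^2\le2\|h_1-h_0\circ T\|_1\le4\Phi .
\]
Hence $\|h_0\circ T-h_0\|_2^2\le12\Phi$. Proposition~\ref{prop:memory} provides a function $H$ of $\omega_{1-n},\dots,\omega_0$ with $\|H-h_0\|_2^2\lesssim1$. Proposition~\ref{prop:poincare} then gives $F$ such that
\begin{equation}\label{eq:key}
\|h_1-F(j_0)\|_2^2+\|h_1-F(j_1)\|_2^2+\cE(F)\lesssim1+\Phi .
\end{equation}
The implicit constant does not depend on $a$ or $b$.

\emph{Lower bound.} We have $h_1=1$ on $\{j_1\in\mathcal A\}$ and $h_1=0$ on $\{j_1\in\mathcal B\}$. Reset $F$ to be $1$ on $\mathcal A$ and $0$ on $\mathcal B$. By \eqref{eq:key}, the change has squared $\ell^2$ norm $\lesssim1+\Phi$. The form $\cE$ is bounded on $\ell^2(\Z)$, so $\capa(a,b)\lesssim1+\Phi$.

\emph{Upper bound.} Let $\chi$ equal $1$ on $\mathcal A$ and $0$ on $\mathcal B$, with $\cE(\chi)=\capa(a,b)$. Put $\nabla\chi:=\chi(j_1)-\chi(j_0)$. This function is $\cF_1$-measurable, and its support has finite measure. By invariance,
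\[
\Phi=\int(Y-Y\circ T)\,\chi(j_1)\,\ud\mu=\int Y\,\nabla\chi\,\ud\mu=\int h_1\nabla\chi\,\ud\mu .
\]
By time reversal, $\int(F(j_0)+F(j_1))\nabla\chi\,\ud\mu=0$. So we may subtract $\frac12(F(j_0)+F(j_1))$ from $h_1$ in the last integral. The Cauchy--Schwarz inequality and \eqref{eq:key} give $\Phi^2\lesssim(1+\Phi)\capa(a,b)$, which implies the upper bound.
\end{proof}

\section{Proof of the recurrence classification}\label{sec:class}

\subsection{A zero--one law}

\begin{proposition}\label{prop:01}
Let $\Omega\subset M$ be $T$-invariant. Suppose that its indicator agrees almost everywhere with a function of the past, and also with a function of the future. Then $\Omega$ or its complement is null.
\end{proposition}

\begin{proof}
Call the two functions $H^-$ and $H^+$, and take them to have values in $\{0,1\}$. Almost everywhere,
\begin{equation}\label{eq:inv}
H^-=H^+\circ T^n\quad\text{for all }n\ge0 .
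\end{equation}
By Proposition~\ref{prop:local}, $G_{ij}=G_{ji}=F(j)$ whenever $(i,j)$ is steep at $j$. In particular, $F(i)=F(j)$ for steep pairs.

\emph{The function $F$ is constant.} Consider the directions from $z_{j+1}$ that reach some edge $e_i$ with $s_i\le2\alpha_i$. They have total length at most $C\sum_i\alpha_i/\tau_{ij}$, which is small by Lemma~\ref{lem:alpha}(b). So some direction at angle at least $\pi/4$ to both $e_j$ and $e_{j+1}$ reaches the interior of an edge $e_i$ with $s_i>2\alpha_i$. Then $(i,j)$ and $(i,j+1)$ are steep, and $F(j)=F(j+1)$.

We shall show that $\mu(\Omega)>0$ forces $G_{ij}=1$ for some pair that is steep at $j$. Applied to the complement, the same argument shows that $\mu(M\setminus\Omega)>0$ forces $G_{ij}=0$ for some such pair. Since $F$ is constant, this will finish the proof.

\emph{A full front exists.} Call a front leaving a pocket \emph{full} if it is a fan of positive size and $H^+\circ T^n=1$ for all $n\ge0$, at $\ud\theta$-almost every ray. If $\mu(\Omega)>0$, then $\bar\pi_{i,\theta}\{H^-=1\}>0$ for some $i$ and $\theta$. By \eqref{eq:deficit}, $\bar\nu_{i,J}\{H^-=1\}>0$ for a short interval $J\ni\theta$.

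For $\bar\nu_{i,J}$-almost every past $v$, the strips of its finite truncations have positive width throughout $J$. They are nested, and their widths tend to zero. Their sides are fronts and fans, by Proposition~\ref{prop:parallax}(a). So the sides converge uniformly to a front $p=W_v(\theta)$, $\theta\in J$, which is also a fan. For each $\theta\in J$, the map $v\mapsto W_v(\theta)$ inverts the map from rays to pasts, and $\bar\nu_{i,J}\le\bar\pi_{i,\theta}$. By Fubini's theorem, for almost every $v$, almost every ray of $W_v$ has past $v$ and satisfies \eqref{eq:inv}. Choosing such a $v$ with $H^-(v)=1$ gives a full front.

\emph{Full fronts grow.} Divide a full front according to the next symbol, and apply $T$. Call the resulting fronts its \emph{children}. They are full, because the change of angle is locally bi-Lipschitz. Passing to a child, we may assume that our front $W$, leaving pocket $i$, has its focal points behind its last collisions. Then the expansion bound in Lemma~\ref{lem:front}(b) applies to it.

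Suppose that $W$ sweeps no edge $e_j$ for which $(i,j)$ is steep at $j$. Then $s_j\le2\alpha_j$ at all but at most two of the edges that it meets. At these edges $f/\tau\le C\sqrt{\alpha_j}/\tau_{ij}$, by Lemma~\ref{lem:pocket}(b). If all children of $W$ have size at most $d$, it follows that the size of $W$ is at most
\[
Cd\Bigl(\sqrt\kappa+\sum_j\sqrt{\alpha_j}/\tau_{ij}\Bigr)\le d/3,
\]
by Lemma~\ref{lem:alpha}(b). So some child has at least twice the size of $W$. Sizes are at most $\pi$, so this cannot be repeated indefinitely. Hence some full front at some $i$ sweeps an edge $e_j$ with $(i,j)$ steep at $j$. By Lemma~\ref{lem:product}(a), $H^+=1$ almost everywhere for $\nu_{ij}$. That is, $G_{ij}=1$.
\end{proof}

\subsection{Recurrence and transience}

We use Hopf's decomposition and ratio theorem \cite[\S\S1.1, 2.2]{aaronson}. An invertible map preserving a $\sigma$-finite measure has a conservative part and a dissipative part, and these are the same for its inverse. Almost every point of the dissipative part visits a given set of finite measure only finitely often. Almost every point of a subset of the conservative part returns to that subset infinitely often. If $T$ is conservative, $f,h\in L^1(\mu)$ and $h>0$, then $\sum_kh\circ T^k=\infty$ and
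\begin{equation}\label{eq:hopf}
\frac{\sum_{k<n}f\circ T^k}{\sum_{k<n}h\circ T^k}\to\Exp_{h\mu}[f/h\mid\mathcal I]\quad\text{almost everywhere},
\end{equation}
where $\mathcal I$ is the invariant $\sigma$-algebra.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sets $\{x_{j_0}\le a\}$ have finite measure and exhaust $M$. So, up to null sets, the dissipative part $\Omega$ is both $\{x_{j_n}\to\infty\text{ as }n\to\infty\}$ and $\{x_{j_n}\to\infty\text{ as }n\to-\infty\}$. By Proposition~\ref{prop:01}, $\Omega$ is null or conull. As $b\to\infty$, the flux $\Phi(a,b)$ decreases to
\[
\Phi(a,\infty)=\mu\{x_{j_0}\le a,\ x_{j_n}>a\text{ for all }n\ge1\}.
\]

(b) If the integral converges, Proposition~\ref{prop:cap} and the lower bound in Theorem~\ref{thm:flux} give $\Phi(a,\infty)>0$ for large $a$. Then $\Omega$ is not null, so it is conull. Along a chord the horizontal coordinate is monotone, and pockets have bounded size. Hence $X_t\to\infty$ almost everywhere.

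(a) If the integral diverges, the upper bound gives $\Phi(a,\infty)=0$ for all large $a$. An escaping trajectory has a last visit to $\{x_j\le a\}$ for each large integer $a$. So $\Omega$ is null, and $T$ is conservative.

In \eqref{eq:hopf}, take $h$ to be a positive integrable function of $j_1$, and $f$ the indicator of a finite cylinder. Dropping finitely many terms does not affect the limit, which is therefore a function of the future. By Lemma~\ref{lem:front}, the itinerary determines the chord, so such $f$ span a dense subspace of $L^1(\mu)$. Hence every invariant set is determined by the future, up to a null set. By time reversal it is also determined by the past. Proposition~\ref{prop:01} now gives ergodicity.
\end{proof}

\appendix

\section{An inequality for functions of the angle}

\begin{lemma}\label{lem:angle}
Let $\cR$ and $s$ be as in \eqref{eq:R}, with $c_0$ small. There are $\alpha_0>0$ and $C<\infty$, depending only on $c_0$, with the following property. Let $\alpha<\alpha_0$ and $S=\{\phi\in(0,\pi):\sin\phi>\alpha\}$. For all measurable $U,V:S\to[0,1]$ there is $F\in[0,1]$ such that
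\[
\int_S\bigl(|U-F|^2+|V-F|^2\bigr)\sin\phi\,\ud\phi\le C\iint_{\cR\cap S^2}|U(\phi)-V(\phi')|^2\sqrt s\,\ud\phi\,\ud\phi' .
\]
\end{lemma}

\begin{proof}
Write $\mathcal Q$ for the double integral, and put $S_0=\{\sin\phi\ge\alpha_0\}$. Every point of $S_0$ has a relative neighbourhood $I\subset S_0$ such that $I\times I'\subset\cR$ for some interval $I'\subset S_0$. The variance of $U$ on $I$ is at most a constant times $\mathcal Q$. So is the squared difference between the mean of $U$ on $I$ and the mean of $V$ on $I'$. The same holds with $U$ and $V$ exchanged, since $\cR$ is symmetric. Cover $S_0$ by finitely many overlapping intervals $I$, and let $F$ be the mean of $U$ on $S_0$. We obtain
\[
\int_{S_0}\bigl(|U-F|^2+|V-F|^2\bigr)\ud\phi\le C(\alpha_0)\mathcal Q .
\]

For $\phi\in S\setminus S_0$ near $0$, average over the $\phi'>\phi$ with $(\phi,\phi')\in\cR$. They form an interval $I_\phi\subset S$ of length $c_0\sqrt s$, where $s=\sin\phi$. This gives
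\[
|U(\phi)-F|^2\sin\phi\le\frac2{c_0}\int_{I_\phi}\bigl(|U(\phi)-V(\phi')|^2+|V(\phi')-F|^2\bigr)\sqrt s\,\ud\phi' .
\]
Integrate over $\phi$. If $\phi'\in I_\phi$, then $\phi\le C\phi'^2$ and $\phi'^2\le C\alpha_0$. So $|V(\phi')-F|^2$ receives weight at most $C\phi'^3\le C\alpha_0\sin\phi'$, where $C$ does not depend on $\alpha_0$. Treat angles near $\pi$, and the function $V$, in the same way. The left-hand side $\mathcal N$ of the lemma then satisfies $\mathcal N\le C(\alpha_0)\mathcal Q+C\alpha_0\mathcal N$. Choose $\alpha_0$ with $C\alpha_0\le1/2$.
\end{proof}

\section{Capacity for the cosine law}\label{app:cap}

\begin{proof}[Proof of Proposition~\ref{prop:cap}]
Put $\Lambda(L):=g(L)^2(\log L)/L$. By concavity, $\Lambda(L')\asymp\Lambda(L)$ when $L'\asymp L$. So the integral in the proposition is comparable to the sum of $1/\Lambda(L)$ over any geometric progression of fixed ratio that runs from about $a$ to about $b$. Also $\log(L/g(L))\asymp\log L$, by (G).

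\emph{Upper bound on the capacity.} For dyadic $L$, let $\chi_L(j)$ be the value at $x_j$ of the function that is $1$ on $[0,L]$, is $0$ on $[2L,\infty)$, and is linear in between. A chord contributing to $\cE(\chi_L)$ meets a rectangle with sides $O(L)$ and $O(g(L))$. Put $s=|\sin\theta|$. Such chords with direction $\theta$ have total width $O(Ls+g(L))$, and along each of them $\chi_L$ changes by $O(\min(1,g(L)/(Ls)))$. Hence
\[
\cE(\chi_L)\lesssim\int_0^{2\pi}(Ls+g(L))\min\Bigl(1,\frac{g(L)}{Ls}\Bigr)^2\ud\theta\lesssim\Lambda(L).
\]
If $L'\ge16L$, a chord contributing to both $\chi_L$ and $\chi_{L'}$ crosses the vertical sections of the domain at $4L$ and $L'/2$. Such chords have measure $O(g(L)g(L')/L')$. Using the Cauchy--Schwarz inequality for the remaining cases, we see that the bilinear form satisfies
\[
|\cE(\chi_L,\chi_{L'})|\lesssim\sqrt{\Lambda(L)\Lambda(L')}\,\sqrt{L/L'}\qquad(L\le L').
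\]
Thus $\cE(\sum t_L\chi_L)\lesssim\sum t_L^2\Lambda(L)$. Sum over the dyadic $L$ with $[L,2L]\subset[a,b]$. Take $t_L$ proportional to $1/\Lambda(L)$, with $\sum t_L=1$. This gives $\capa(a,b)\lesssim(\sum1/\Lambda(L))^{-1}$.

\emph{Lower bound on the capacity.} Let $F$ be admissible. Let $F^+(x)$ and $F^-(x)$ be its values on the upper and lower edges above and below the point $(x,0)$. Let $\bar F(L)$ be the mean of $F^+$ on $[L,2L]$, and let $\cE_L$ be the part of $\cE(F)$ coming from pairs of edges that meet $\{L\le x\le17L\}$. Consider a chord between opposite walls in this range, with length $\tau$. Both of its sines are $\gtrsim g(L)/\tau$. So $\mu$ has density $\gtrsim g(L)^2/\tau^3$ with respect to its endpoints. Passing from $F^+(x)$ to $F^+(x+2t)$ by way of $F^-(x+t)$, we get
\[
\cE_L\gtrsim g(L)^2\int_{g(L)}^{4L}\frac{E(t)}{t^3}\,\ud t,\qquad E(t):=\int_L^{9L}|F^+(x+2t)-F^+(x)|^2\,\ud x .
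\]
For $N\in\N$, split an increment into $N$ equal steps and use the Cauchy--Schwarz inequality. This gives
\begin{align*}
L^2|\bar F(4L)-\bar F(L)|^2&\le\int_{2L}^{7L}\int_L^{2L}|F^+(x+u)-F^+(x)|^2\,\ud x\,\ud u\\
&\le N^2\int_{2L}^{7L}E\Bigl(\frac u{2N}\Bigr)\ud u\lesssim L^3\int_{L/N}^{4L/N}\frac{E(t)}{t^3}\,\ud t .
\end{align*}
Sum over $N=1,4,16,\dots$ up to $L/g(L)$. There are $\asymp\log L$ terms, and their ranges of integration do not overlap. Hence $\Lambda(L)|\bar F(4L)-\bar F(L)|^2\lesssim\cE_L$. Along $L=a/4,a,4a,\dots$, the mean $\bar F(L)$ starts at $1$ and is $0$ once $L\ge2b$. Since $\sum_L\cE_L\lesssim\cE(F)$, a final application of the Cauchy--Schwarz inequality gives $1\lesssim\cE(F)\sum_{L<2b}1/\Lambda(L)$.
\end{proof}

\end{document}
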